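\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,times,hyperref}

\title{The chromatic number of Euclidean space with a forbidden regular simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defi}{Definition}[section]
\newtheorem{definition}[defi]{Definition}
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{remark}[defi]{Remark}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{example}[defi]{Example}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\bf 1}}
\newcommand{\e}{{\bf e}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
We prove that, for every $k$ and all sufficiently large $n$, more than $1.1^n$ colors are needed to color $\R^n$ without a monochromatic regular unit simplex with $k$ vertices, and that a measurable set containing no such simplex has density at most $1.1^{-n}$. In the earlier bounds, the base of the exponential tends to $1$ as $k$ grows. We obtain a bound of the same kind for sets on the sphere without $k$ points with pairwise inner product $t>0$; its exponent is asymptotically optimal for large $k$ and small $t$. The proof finds approximate simplices with the help of correlated Brownian motions, and makes them exact by a spectral estimate on the links of the complex of simplices.
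\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The chromatic number $\chi(\R^n)$ of Euclidean space is the least number of colors in a coloring of $\R^n$ in which points at distance $1$ receive different colors. Frankl and Wilson \cite{FW} proved that it grows exponentially with $n$. The classical estimates of Raigorodskii \cite{Ra} and of Larman and Rogers \cite{LR} are
\begin{equation}\label{eq:classical}
(1.239\ldots+o(1))^n\leq \chi(\R^n)\leq (3+o(1))^n.
\end{equation}

This paper is about the higher dimensional version of this problem, which belongs to Euclidean Ramsey theory \cite{EGM}. For $k\geq 2$, the sets of $k$ points of $\R^n$ with pairwise distance $1$ are the maximal faces of a simplicial complex. A set of points is \emph{independent} if it contains no maximal face. We write $\chi(\R^n,k)$ for the least number of independent sets covering $\R^n$, and $m(\R^n,k)$ for the supremum of the upper densities of measurable independent sets.

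Frankl and R\"odl \cite{FR} showed that $\chi(\R^n,k)$ is exponential in $n$ for every fixed $k$. Explicit bases were given by Sagdeev \cite{Sa} and, for triangles, by Naslund \cite{Na}. Castro-Silva, de Oliveira Filho, Slot and Vallentin \cite{COSV} used a recursive Lov\'asz theta number to bound $m(\R^n,k)$ by $e^{-cn}$ with $c$ of order $1/k^2$. The best lower bound that we know of is due to Kupavskii, Sagdeev and Zakharov \cite{KSZ}. Together with the upper bound of Prosanov \cite{Pr}, it reads
\begin{equation}\label{eq:known}
\big((1.239\ldots)^{1/k}+o(1)\big)^n\leq \chi(\R^n,k)\leq \bigg(1+\sqrt{\frac{2k}{k-1}}+o(1)\bigg)^n.
\end{equation}
As $k$ grows, the base on the left tends to $1$ and the base on the right to $1+\sqrt2$. This leaves open a basic question: does the true base tend to $1$, or is there an exponential lower bound that is common to all regular simplices?

We will show that there is such a bound. For every $k\geq 2$ and all $n\geq n_0(k)$,
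\begin{equation}\label{eq:main}
\chi(\R^n,k)>1.1^n \quad\text{and}\quad m(\R^n,k)\leq 1.1^{-n}
\end{equation}
(Theorem \ref{th:euclid}). No measurability is required of the coloring. Thus $\log\chi(\R^n,k)$ is of order $n$, with constants that do not depend on $k$. The bound \eqref{eq:main} improves on \eqref{eq:known} for every $k\geq 3$; for triangles, the base in \eqref{eq:known} is $1.0742\ldots$. We do not improve \eqref{eq:classical}, and we do not expect the constant $1.1$ to be optimal.

We derive \eqref{eq:main} from a result on the sphere. Let $m(S^{n-1},k,t)$ be the supremum of the normalized measures of subsets of $S^{n-1}$ without $k$ points with pairwise inner product $t$. For $t>0$, the method of \cite{COSV} gives an exponential bound whose base again tends to $1$ with $k$. For $t=0$, a case studied by Zakharov \cite{Za}, spherical caps show that this loss cannot be avoided. We will see that it can be avoided for every $t\in(0,1)$. In particular, for $0<t\leq 2/7$ and $n\geq n_0(k,t)$,
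\begin{equation}\label{eq:main sphere}
m(S^{n-1},k,t)\leq e^{-t(1-t)n/2}
\end{equation}
(Theorem \ref{th:sphere}). Among bounds that hold for all $k$, this exponent is optimal up to a factor $1+O(t)$.

One step of our proof resembles an argument in the work of Bachoc, Gundert and Passuello \cite{BGP} on the theta number of simplicial complexes. Following an idea of Garland \cite{Ga}, they localize a quadratic form at the faces of codimension two, whose links are graphs, and so bound the theta number of a complex by that of its links \cite[Section 9]{BGP}. Since this is done in one step, the dimension of the complex costs only a constant factor. By contrast, the recursion of \cite{COSV} passes through the links of faces of every dimension, and the exponent deteriorates at each level. We do not compute a theta number. Instead, we take the Fourier transform of the distribution of the edge lengths of a random $k$-tuple, and bound it by the norm of an operator acting on two points only. It follows that this distribution has a density with about $n/2$ derivatives. If a compact set contains no exact simplex, this density vanishes to infinite order at one point, and then the set contains very few approximate simplices.

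It remains to find many approximate simplices in a set of exponentially small measure. For this, we run copies of a Brownian motion conditioned to end in the set, in the representation of F\"ollmer \cite{Fo, Leh}. The copies are correlated through one shared Gaussian vector. Ramsey's theorem makes them equidistant, at no cost in the exponent, and their common distance is steered to the right value by choosing the correlation step by step. Families of equidistant replicas, and correlated inputs to a single process, are familiar from the theory of spin glasses \cite{Su, HS}. The use of Fourier decay to count simplices goes back to Bourgain \cite{Bo}, and our passage from measurable sets to lattices uses the circle method and a restriction to residue classes in the manner of Magyar \cite{Ma}.

Sections 2 and 3 contain the estimates on links and the facts about Brownian motion that we need. Section 4 constructs approximate simplices, and Section 5 proves the bound for the sphere. Section 6 transfers it to finite subsets of $\R^n$ and to arbitrary colorings.

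\section{Simplices and their links}\label{sec:links}

Throughout, $k\geq2$ is the number of vertices of the simplex and $E=\binom k2$ is its number of edges. The coordinates of $\R^E$ are indexed by the pairs $i<j$, and $\one\in\R^E$ is the all-ones vector. For $x=(x_1,\dots,x_k)\in(\R^n)^k$, let
\begin{equation*}
G(x)=(x_i\cdot x_j)_{i<j},\qquad D(x)=(|x_i-x_j|^2)_{i<j}.
\end{equation*}
We write $\omega$ for the uniform probability measure on $S^{n-1}$, and $\e(u)=\exp(2\pi\sqrt{-1}\,u)$.

The simplices that contain $k-2$ given vertices form a graph, the \emph{link} of these vertices. The next lemma is the Fourier version of the restriction to a link. For a probability measure $\mu$ on $\R^n$ and $s\in\R$, let $\kappa_\mu(s)$ be the norm of the integral operator on $L^2(\mu)$ with kernel $\e(s\,x\cdot y)$. We have $\kappa_\mu(-s)=\kappa_\mu(s)\leq1$.

\begin{lemma}\label{lem:link}
Let $f$ be a Borel function with $|f|\leq1$ and let $\theta\in\R^E$. Then
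\begin{align*}
\Big|\int \e(\theta\cdot G(x))\prod_i f(x_i)\,d\mu^k(x)\Big|&\leq\min_{i<j}\kappa_\mu(\theta_{ij}),\\
\Big|\int \e(\theta\cdot D(x))\prod_i f(x_i)\,d\mu^k(x)\Big|&\leq\min_{i<j}\kappa_\mu(2\theta_{ij}).
\end{align*}
\end{lemma}

\begin{proof}
Fix a pair $i<j$ and all the variables other than $x_i,x_j$. The first integrand becomes $u(x_i)\,\e(\theta_{ij}x_i\cdot x_j)\,v(x_j)$ with $|u|,|v|\leq1$. Its integral over $x_i,x_j$ has absolute value at most $\kappa_\mu(\theta_{ij})$. We then integrate over the other variables. The second integrand has the same form, with $-2\theta_{ij}$ in place of $\theta_{ij}$.
\end{proof}

\begin{example}\label{ex:sphere}
Let $\mu=\omega$, $n\geq4$ and $\nu=n/2-1$. By the Funk--Hecke formula (see \cite[Chapter IV]{SW}), the operator acts on spherical harmonics of degree $l$ as a scalar of absolute value $\Gamma(\nu+1)(\pi|s|)^{-\nu}|J_{\nu+l}(2\pi|s|)|$. The Bessel function is bounded by $1$ and $\Gamma(\nu+1)\leq\nu^\nu$, so
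\begin{equation*}
\kappa_\omega(s)\leq\Big(\frac{n}{2\pi|s|}\Big)^{\nu}.
\end{equation*}
\end{example}

\begin{example}\label{ex:cube}
If $\mu$ is Lebesgue measure on $[0,1]^n$, Plancherel's theorem gives $\kappa_\mu(s)\leq|s|^{-n/2}$. If $\mu$ is uniform on the grid $V_L:=\{0,\dots,L-1\}^n$, and $s=a/q$ is a reduced fraction such that $q$ divides $L$, then Plancherel's theorem in $(\Z/q\Z)^n$ gives $\kappa_\mu(s)=q^{-n/2}$.
\end{example}

For other frequencies on the grid, we need a standard estimate of large sieve type.

\begin{lemma}\label{lem:grid}
There is an absolute constant $C$ with the following property. Let $\mu$ be uniform on $V_L$, $L\geq2$, and let $s=a/q+\zeta$, where $a/q$ is reduced, $1\leq q\leq L$ and $|\zeta|\leq1/(qL)$. Then
\begin{equation*}
\kappa_\mu(s)\leq\Big(\frac{C}{\max(q,\,qL^2|\zeta|)}\Big)^{n/2}.
\end{equation*}
\end{lemma}

\begin{proof}
The operator is a tensor power, so we can assume $n=1$. The nonnegative function $\phi(u)=\sin^2(\pi(u-\frac12))/(2u-1)^2$ is at least $1$ on $[0,1]$, and its Fourier transform vanishes outside $(-1,1)$. By Poisson summation, $\Phi(u)=\sum_{y\in\Z}\phi(y/L)\e(uy)$ vanishes when $\dist(u,\Z)\geq1/L$, and $|\Phi|\leq\Phi(0)=\pi^2L/4$. Let $M$ be the number of integers $h$ with $|h|<L$ and $\dist(sh,\Z)\leq1/L$. For complex numbers $c_0,\dots,c_{L-1}$,
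\begin{equation*}
\sum_{y=0}^{L-1}\Big|\sum_x c_x\e(sxy)\Big|^2\leq\sum_{x,x'}c_x\overline{c_{x'}}\,\Phi(s(x-x'))\leq\frac{\pi^2}{4}LM\sum_x|c_x|^2.
\end{equation*}
Hence $\kappa_\mu(s)^2\leq\pi^2M/(4L)$.

An integer $h$ counted by $M$ satisfies $\dist(ah/q,\Z)\leq2/q$, so it lies in one of at most five classes modulo $q$. Each class contains at most $3L/q$ integers with $|h|<L$. Moreover, for $h$ in a given class, the number $h\zeta\in[-1,1]$ must lie in one of at most four intervals of length $2/L$. If $\zeta\neq0$, this leaves at most $4(1+2/(Lq|\zeta|))\leq12/(Lq|\zeta|)$ possibilities. So $M\leq60L/\max(q,qL^2|\zeta|)$.
\end{proof}

\section{Conditioned Brownian motion}\label{sec:brownian}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. In this section and the next, we use the normalized inner product and norm
\begin{equation*}
\la x,y\ra=\frac{x\cdot y}{n},\qquad \|x\|=\frac{|x|}{\sqrt n}.
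\end{equation*}
The following result is the special case of F\"ollmer's representation that we need.

\begin{theorem}[\cite{Fo}; see also \cite{Leh, Leo}]\label{th:follmer}
Let $B\subset\R^n$ be a Borel set with $\gamma(B)>0$. Let $(Y_s)_{0\leq s\leq1}$ be a standard Brownian motion in $\R^n$ conditioned on $Y_1\in B$. There is a process $v$, progressively measurable for the filtration of $Y$, such that $W_s=Y_s-\int_0^sv_r\,dr$ is a standard Brownian motion for this filtration,
\begin{equation*}
\EE\int_0^1|v_s|^2ds=2\log\frac1{\gamma(B)},
\end{equation*}
and almost surely
\begin{equation*}
\log\frac1{\gamma(B)}=\int_0^1v_s\cdot dW_s+\frac12\int_0^1|v_s|^2ds.
\end{equation*}
\end{theorem}

We observe this process at the times $s_j=j/J$, where $J$ is a positive integer. Put $\sigma=J^{-1/2}$ and $Z_j=Y_{s_j}$. Then $Z_0=0$ and
\begin{equation}\label{eq:steps}
Z_j=Z_{j-1}+\sigma(g_j+u_j),\qquad g_j=\frac{W_{s_j}-W_{s_{j-1}}}{\sigma},\quad u_j=\frac1\sigma\int_{s_{j-1}}^{s_j}v_s\,ds.
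\end{equation}
The vector $g_j$ is standard Gaussian. It is determined by the path up to time $s_j$, and it is independent of the path up to time $s_{j-1}$.

Suppose that $\gamma(B)\geq e^{-bn/2}$ with $0<b<1$. By It\^o's isometry, $\int v\cdot dW$ has mean $0$ and variance at most $bn$. Since $\sum_j|u_j|^2\leq\int|v_s|^2ds$, Chebyshev's inequality gives, for $\epsilon>0$,
\begin{equation}\label{eq:budget}
\PP\Big(\sum_{j=1}^J\|u_j\|^2>b+\epsilon\Big)\leq\frac{4b}{\epsilon^2n}.
\end{equation}
In particular, for fixed $J$, we have $\|Z_j\|\leq3$ for all $j$ with probability tending to $1$ as $n\to\infty$.

\section{Approximate simplices on the sphere}\label{sec:approximate}

The range of parameters that our construction can handle is the following.

\begin{definition}\label{def:admissible}
A pair $(t,b)$ with $0<b<t<1$ is \emph{admissible} if
\begin{equation*}
\Theta:=\max_{0\leq y\leq b}\bigg(\sqrt{t+\frac{y^2}{2(t-b)}}+\sqrt{b-y}\bigg)<1.
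\end{equation*}
\end{definition}

\begin{example}\label{ex:admissible}
For every $t\in(0,1)$, the pair $(t,b)$ is admissible if $b$ is small enough. For $0<t\leq2/7$ we can take $b=t(1-t)$. Indeed, with $y=bs$ and $0\leq s\leq1$, the expression to be maximized is
\begin{equation*}
\sqrt{t+(1-t)^2s^2/2}+\sqrt{t(1-t)(1-s)}.
\end{equation*}
It is nondecreasing in $t$ on $(0,1/2]$. At $t=2/7$, we bound the first term by a chord and the second by a tangent, and get
\begin{equation*}
\frac{\sqrt{14+12.5s^2}+\sqrt{10(1-s)}}{7}\leq\frac{(3.75+1.41s)+(3.17-1.58s)}{7}\leq\frac{6.92}{7}.
\end{equation*}
\end{example}

\begin{proposition}\label{prop:approximate}
Let $(t,b)$ be admissible and let $K=2+b/2-\frac12\log(1-\Theta^2)$. Let $k\geq2$ and $\eta>0$. If $n$ is large enough, then every Borel set $A\subset S^{n-1}$ with $\omega(A)\geq e^{-bn/2}$ satisfies
\begin{equation}\label{eq:approximate}
\omega^k\big(\{x\in A^k\ :\ |x_i\cdot x_j-t|\leq\eta\text{ for all }i<j\}\big)\geq e^{-Kkn}.
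\end{equation}
\end{proposition}

It will be essential that $K$ does not depend on $\eta$. The rest of this section is the proof of the proposition. We argue by contradiction, and assume that a counterexample $A=A_n$ is given for each $n$ in an infinite set of dimensions. Until the end of the section, $n\to\infty$ within this set. We fix an integer $J$, large in terms of $t$, $b$ and $\eta$, and apply Section \ref{sec:brownian} to the cone
\begin{equation*}
B=\{x\neq0\ :\ x/|x|\in A\},
\end{equation*}
for which $\gamma(B)=\omega(A)$. The direction of the endpoint $Z_J$ is uniformly distributed on $A$. Its length is distributed as that of a standard Gaussian vector, so $\|Z_J\|\to1$ in probability.

\subsection{Replicas}

Let $a_1,\dots,a_J$ be real numbers with $\sum a_j^2<1$, which we call \emph{weights}. They will not depend on $n$. With a standard Gaussian vector $g_0$ independent of $Y$, we form the standard Gaussian vector
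\begin{equation*}
\xi=\sum_{j=1}^Ja_jg_j+\Big(1-\sum_{j=1}^Ja_j^2\Big)^{1/2}g_0.
\end{equation*}
The \emph{replicas} $Y^1,Y^2,\dots$ are conditionally independent given $\xi$, and each pair $(\xi,Y^i)$ is distributed as $(\xi,Y)$. We write $Z^i_j$, $g^i_j$, $u^i_j$ for the vectors \eqref{eq:steps} of the $i$-th replica. The replicas are exchangeable and each of them satisfies \eqref{eq:budget}.

\begin{lemma}\label{lem:replicas}
The replicas have the following properties.
\begin{enumerate}
\item The joint law of $\xi$ and of the replicas up to time $s_j$ depends on the weights only through $a_1,\dots,a_j$.
\item For each $j$, the vectors $g_j^i-a_j\xi$, $i\geq1$, are independent centered Gaussian vectors with covariance $(1-a_j^2)I$.
\item Suppose that $\sum a_j^2\leq\Theta^2$. Given a value of $\xi$ with $\|\xi\|^2\leq2$, the direction of $Z_J^i$ has density at most $e^{(K-1)n}\one_A$ with respect to $\omega$.
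\end{enumerate}
\end{lemma}

\begin{proof}
The vector $\xi-\sum_{l\leq j}a_lg_l$ is Gaussian with covariance $(1-\sum_{l\leq j}a_l^2)I$ and is independent of $Y$ up to time $s_j$. This determines the joint law of $\xi$ and this part of $Y$, and (1) follows. For (2), note that $g_j-a_j\xi$ and $\xi$ are jointly Gaussian and uncorrelated, hence independent, and use the conditional independence of the replicas.

Given $Y$, the vector $\xi$ is Gaussian with covariance $(1-\sum a_j^2)I$, so its conditional density is at most $(2\pi(1-\Theta^2))^{-n/2}$. Its unconditional density at a point with $\|\xi\|^2\leq2$ is at least $(2\pi)^{-n/2}e^{-n}$. By Bayes' formula, conditioning on this value of $\xi$ multiplies the law of $Y$ by at most $(1-\Theta^2)^{-n/2}e^n$. The unconditional law of the direction of $Z_J$ has density $\one_A/\omega(A)\leq e^{bn/2}\one_A$, which proves (3).
\end{proof}

\subsection{Equidistant replicas}

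The inner products between replicas need not be concentrated. We therefore work with values that many replicas take simultaneously with a probability that does not tend to zero.

\begin{definition}
Let $0\leq j\leq J$ and $\sum_{l\leq j}a_l^2<1$. A sequence of pairs of real numbers $(o_l,h_l)_{1\leq l\leq j}$ is \emph{recurrent} for $a_1,\dots,a_j$ if, for all $N\geq2$ and $\epsilon>0$, the probability of the event
\begin{equation}\label{eq:recurrent}
|\la Z_l^i,Z_l^{i'}\ra-o_l|\leq\epsilon,\quad|\la\xi,Z_l^i\ra-h_l|\leq\epsilon\qquad(1\leq l\leq j,\ 1\leq i<i'\leq N)
\end{equation}
does not tend to $0$ as $n\to\infty$.
\end{definition}

By Lemma \ref{lem:replicas}(1), this notion does not depend on the later weights. The empty sequence is recurrent.

\begin{lemma}\label{lem:extension}
Let $j<J$, let $(o_l,h_l)_{l\leq j}$ be recurrent for $a_1,\dots,a_j$, and let $a_{j+1}$ satisfy $\sum_{l\leq j+1}a_l^2<1$. Then the sequence can be extended by a pair $(o_{j+1},h_{j+1})$ to a recurrent sequence for $a_1,\dots,a_{j+1}$.
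\end{lemma}

\begin{proof}
Suppose not. Then for each $z\in[-9,9]^2$ there are $N_z$ and $\epsilon_z$ for which the event \eqref{eq:recurrent}, for the sequence extended by $z$, has probability tending to $0$. Cover $[-9,9]^2$ by finitely many of the open squares with center $z$ and side $2\epsilon_z$. Let $N$ be the largest $N_z$ and $\epsilon$ the smallest $\epsilon_z$ among these squares. By Ramsey's theorem, there is $N'$ such that every coloring of the pairs of $\{1,\dots,N'\}$ by these squares has a monochromatic set of size $N$.

With a probability that does not tend to $0$, the original sequence satisfies \eqref{eq:recurrent} with parameters $N'$ and $\epsilon$, and moreover $\|\xi\|\leq3$ and $\|Z_{j+1}^i\|\leq3$ for all $i\leq N'$. On this event, color each pair $i<i'$ by a square containing the point
\begin{equation*}
\big(\la Z_{j+1}^i,Z_{j+1}^{i'}\ra,\ \la\xi,Z_{j+1}^i\ra\big).
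\end{equation*}
Some $N$ indices are monochromatic, and the corresponding replicas satisfy \eqref{eq:recurrent} for the extension by the center of their square. By exchangeability, this has probability tending to $0$ for each given set of indices and each given square. There are finitely many of these, so we have a contradiction.
\end{proof}

We cannot choose the new pair in Lemma \ref{lem:extension}, but it is constrained by \eqref{eq:budget}. We set $o_0=h_0=0$.

\begin{lemma}\label{lem:constraint}
Let $(o_l,h_l)_{l\leq j}$ be recurrent for $a_1,\dots,a_j$. Then $o_l\geq h_l^2$, and the numbers
\begin{equation*}
w_l=\sqrt{o_l-h_l^2},\qquad p_l=\frac{|w_l-w_{l-1}|}{\sigma},\qquad q_l=\frac{h_l-h_{l-1}}{\sigma}-a_l
\end{equation*}
satisfy $\sum_{l=1}^j(p_l^2+q_l^2)\leq b$.
\end{lemma}

\begin{proof}
Fix $N\geq1$ and denote by a bar the average over the first $N$ replicas. By \eqref{eq:budget} and Lemma \ref{lem:replicas}(2), the following inequalities hold for all $i\leq N$ and $l\leq j$ with probability tending to $1$:
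\begin{equation*}
\big|\|\xi\|-1\big|\leq\frac1N,\qquad\|Z_l^i\|\leq3,\qquad\sum_{l\leq j}\|u_l^i\|^2\leq b+\frac1N,\qquad\|\bar g_l-a_l\xi\|^2\leq\frac2N.
\end{equation*}
So there are a dimension $n$ and an outcome for which they hold together with \eqref{eq:recurrent}, taken with $N+1$ replicas and $\epsilon=1/N$. For this outcome,
\begin{equation*}
\|\bar Z_l\|^2=o_l+O(1/N),\qquad\la\xi,\bar Z_l\ra=h_l+O(1/N),\qquad\sum_{l\leq j}\|\bar u_l\|^2\leq b+1/N,
\end{equation*}
and $\bar Z_l-\bar Z_{l-1}-\sigma a_l\xi-\sigma\bar u_l$ has norm $O(N^{-1/2})$.

As $N\to\infty$ along a subsequence, the Gram matrix of the vectors $\xi,\bar Z_l,\bar u_l$ converges. The limit is the Gram matrix of vectors $e,z_l,v_l$ in a Euclidean space such that $z_0=0$ and
\begin{equation*}
|e|=1,\quad|z_l|^2=o_l,\quad e\cdot z_l=h_l,\quad z_l=z_{l-1}+\sigma a_le+\sigma v_l,\quad\sum_{l\leq j}|v_l|^2\leq b.
\end{equation*}
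Thus $o_l\geq h_l^2$, and $w_l$ is the length of the component of $z_l$ orthogonal to $e$. We have $q_l=e\cdot v_l$, and $p_l\leq|v_l-q_le|$ by the triangle inequality. Hence $p_l^2+q_l^2\leq|v_l|^2$.
\end{proof}

\subsection{The choice of the weights}

We want the last inner product $o_J=h_J^2+w_J^2$ to be close to $t$. The weights act on $h_j$, and we use them to compensate for the changes of $w_j$.

\begin{lemma}\label{lem:weights}
There are weights with $\sum a_j^2\leq\Theta^2$ and a recurrent sequence $(o_l,h_l)_{l\leq J}$ for them such that $|o_J-t|\leq C'\sigma$, where $C'$ depends only on $t$ and $b$.
\end{lemma}

\begin{proof}
For a recurrent sequence, put $y_l=p_1^2+\dots+p_l^2$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:constraint},
\begin{equation*}
w_l^2\leq\sigma^2(p_1+\dots+p_l)^2\leq y_l\leq b.
\end{equation*}
So $\psi_l:=\sqrt{t-w_l^2}$ is at least $\sqrt{t-b}$, and
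\begin{equation}\label{eq:psi}
(\psi_l-\psi_{l-1})^2=\frac{\sigma^2p_l^2(w_l+w_{l-1})^2}{(\psi_l+\psi_{l-1})^2}\leq\frac{\sigma^2p_l^2(y_l+y_{l-1})}{2(t-b)}=\sigma^2\,\frac{y_l^2-y_{l-1}^2}{2(t-b)}.
\end{equation}

We proceed by induction on $j$. Given $a_1,\dots,a_{j-1}$ and a recurrent sequence of length $j-1$, we define $a_j$ by
\begin{equation}\label{eq:rule}
h_{j-1}+\sigma a_j=s_j\psi_{j-1}.
\end{equation}
We must check that $\sum_{l\leq j}a_l^2\leq\Theta^2$; Lemma \ref{lem:extension} then extends the sequence. At the earlier steps, \eqref{eq:rule} gave $h_l=s_l\psi_{l-1}+\sigma q_l$. Therefore, with $q_0=0$ and $\psi_{-1}=\psi_0$,
\begin{equation*}
a_l=d_l-q_{l-1},\qquad d_l=\frac{s_l\psi_{l-1}-s_{l-1}\psi_{l-2}}{\sigma}\qquad(1\leq l\leq j).
\end{equation*}
Since $\sigma^2=s_l-s_{l-1}$, expanding the square gives
\begin{equation*}
d_l^2=s_l\psi_{l-1}^2-s_{l-1}\psi_{l-2}^2+s_ls_{l-1}\frac{(\psi_{l-1}-\psi_{l-2})^2}{\sigma^2}.
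\end{equation*}
We sum over $l\leq j$ and use \eqref{eq:psi}. With $y=y_{j-1}$ we find
\begin{equation*}
\sum_{l\leq j}d_l^2\leq t+\frac{y^2}{2(t-b)},\qquad\sum_{l\leq j}q_{l-1}^2\leq b-y,
\end{equation*}
where the second inequality is Lemma \ref{lem:constraint}. By the triangle inequality and Definition \ref{def:admissible}, $\sum_{l\leq j}a_l^2\leq\Theta^2$, as required.

After $J$ steps we have $h_J=\psi_{J-1}+\sigma q_J$. By \eqref{eq:psi}, $|h_J-\psi_J|\leq\sigma(\sqrt b+b/\sqrt{t-b})$. Finally, $o_J-t=h_J^2-\psi_J^2$ and $\psi_J\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approximate}]
Take $J$ so large that $C'\sigma<\eta/2$, and use the weights of Lemma \ref{lem:weights}. We know that $\|\xi\|$ and the norms $\|Z_J^i\|$ tend to $1$ in probability. So, by recurrence, the following event has a probability that does not tend to $0$: we have $\|\xi\|^2\leq2$, and the directions of $Z_J^1,\dots,Z_J^k$ form an element of the set in \eqref{eq:approximate}. On the other hand, these directions are independent given $\xi$, and we assumed that \eqref{eq:approximate} fails. By Lemma \ref{lem:replicas}(3), the probability of this event is at most $e^{(K-1)kn}e^{-Kkn}$, which tends to $0$. This is a contradiction.
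\end{proof}

\section{Independent sets on the sphere}\label{sec:sphere}

We now combine Proposition \ref{prop:approximate} with the estimate on links.

\begin{theorem}\label{th:sphere}
For every $t\in(0,1)$ there is $c(t)>0$ such that, for every $k\geq2$ and all $n\geq n_0(k,t)$,
\begin{equation*}
m(S^{n-1},k,t)\leq e^{-c(t)n}.
\end{equation*}
For $t\leq2/7$ we can take $c(t)=t(1-t)/2$.
\end{theorem}

\begin{proof}
By Example \ref{ex:admissible}, it is enough to prove the bound with $c(t)=b/2$ for every admissible pair $(t,b)$. Let $K$ be as in Proposition \ref{prop:approximate}, and define $\eta$ by
\begin{equation*}
14E\eta=e^{-5(Kk+1)}.
\end{equation*}
Let $n$ be large, and suppose that a set $A$ with $\omega(A)>e^{-bn/2}$ contains no $k$ points with pairwise inner product $t$. By inner regularity, we can assume that $A$ is compact.

Consider the image under $G$ of the restriction of $\omega^k$ to $A^k$. By Lemma \ref{lem:link} and Example \ref{ex:sphere}, its Fourier transform satisfies
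\begin{equation*}
\Big|\int_{A^k}\e(\theta\cdot G(x))\,d\omega^k(x)\Big|\leq\min\bigg(1,\Big(\frac{n}{2\pi\|\theta\|_\infty}\Big)^{\nu}\bigg),\qquad\nu=\frac n2-1.
\end{equation*}
Let $d=\lfloor n/4\rfloor$. For large $n$ we have $\nu>d+E$. So the image measure has a density $\varphi$ on $\R^E$ that is $d$ times continuously differentiable. For $w\in\R^E$, Fourier inversion and the substitution $\theta=n\theta'/(2\pi)$ bound the $d$-th derivative in the direction $w$, at every point, by
\begin{align*}
|\partial_w^d\varphi|&\leq(n\|w\|_1)^d\Big(\frac n{2\pi}\Big)^E\int_{\R^E}\|\theta'\|_\infty^d\min\big(1,\|\theta'\|_\infty^{-\nu}\big)\,d\theta'\\
&=(n\|w\|_1)^d\Big(\frac n\pi\Big)^E\Big(\frac E{d+E}+\frac E{\nu-d-E}\Big)\leq n^E(n\|w\|_1)^d.
\end{align*}

The compact set $G(A^k)$ does not contain $t\one$. Hence $\varphi$ vanishes in a neighborhood of this point, together with its derivatives. We apply Taylor's formula and use $d!\geq(d/e)^d$ and $d\geq n/5$. For $\|w\|_\infty\leq\eta$ this gives
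\begin{equation*}
\varphi(t\one+w)\leq\frac{n^E(nE\eta)^d}{d!}\leq n^E(5eE\eta)^d\leq n^E(14E\eta)^{n/5}=n^Ee^{-(Kk+1)n}.
\end{equation*}
Integrating over $w$, we see that the left-hand side of \eqref{eq:approximate} is at most $(2\eta n)^Ee^{-(Kk+1)n}$. For large $n$ this is less than $e^{-Kkn}$, which contradicts Proposition \ref{prop:approximate}.
\end{proof}

\begin{remark}
If $x_1,\dots,x_k$ are unit vectors with pairwise inner product $t\geq0$, their average has length $\sqrt{t+(1-t)/k}$. So they cannot all lie in the open cap where the first coordinate exceeds this number, and
\begin{equation*}
m(S^{n-1},k,t)\geq\big((1-t)(1-1/k)\big)^{n/2+o(n)}.
\end{equation*}
An exponent that is valid for all $k$ is therefore at most $-\frac12\log(1-t)=t/2+O(t^2)$. This shows that Theorem \ref{th:sphere} fails for $t=0$, and that its exponent is optimal up to a factor $1+O(t)$.
\end{remark}

\section{Chromatic numbers}\label{sec:chromatic}

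An arbitrary coloring of $\R^n$ need not be measurable, so we prove \eqref{eq:main} by exhibiting a finite set with small independence number.

\begin{theorem}\label{th:euclid}
For every $k\geq2$ and all $n\geq n_0(k)$, there is a finite set $V\subset\R^n$ such that every subset of $V$ with at least $1.1^{-n}|V|$ elements contains $k$ points with pairwise distance $1$. Consequently,
\begin{equation*}
\chi(\R^n,k)>1.1^n\quad\text{and}\quad m(\R^n,k)\leq1.1^{-n}.
\end{equation*}
\end{theorem}

Throughout this section, $n$ is fixed and large in terms of $k$, and
\begin{equation*}
\delta=1.1^{-n},\qquad\tau=\frac{10}{7n^4}.
\end{equation*}
We call a subset $S$ of the grid $V_L$ \emph{independent} if no $x\in S^k$ satisfies $D(x)=\tau L^2\one$. The set $V$ will be a dilate of such a grid.

\subsection{Measurable subsets of the cube}

For a Borel function $f:[0,1]^n\to[0,1]$, extended by zero to $\R^n$, let
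\begin{equation*}
T_f(\zeta)=\int\e(\zeta\cdot D(x))\prod_if(x_i)\,dx\qquad(\zeta\in\R^E).
\end{equation*}
By Lemma \ref{lem:link} and Example \ref{ex:cube}, $T_f$ is integrable. So the image under $D$ of the measure $\prod_if(x_i)\,dx$ has the continuous density
\begin{equation*}
\varphi_f(u)=\int T_f(\zeta)\,\e(-\zeta\cdot u)\,d\zeta.
\end{equation*}

\begin{proposition}\label{prop:positive}
If $\int f\geq\delta$, then $\varphi_f(\tau\one)>0$.
\end{proposition}

\begin{proof}
Let $S\subset[0,1]^n$ be the set of Lebesgue density points of $\{f>0\}$. Its measure is at least $\delta$. Consider spheres of radius $\varrho=n^{-2}$ with center in $[-\varrho,1+\varrho]^n$. By Fubini's theorem, the normalized measure of $S$ on one of them is at least $\delta(1+2\varrho)^{-n}$. This exceeds $e^{-5n/49}$, because $\log1.1<0.096<5/49$. By Theorem \ref{th:sphere} with $t=2/7$, there is $x\in S^k$ with all squared distances equal to $2\varrho^2(1-2/7)=\tau$.

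The function
\begin{equation*}
F(u_2,\dots,u_k)=\int f(h)f(h+u_2)\cdots f(h+u_k)\,dh
\end{equation*}
is continuous, since translation is continuous in $L^1$. It is positive at $u^*=(x_i-x_1)_{i\geq2}$, since every $x_i$ is a density point of $\{f>0\}$. For a cube $U\subset\R^E$ centered at $\tau\one$,
\begin{equation*}
\int_U\varphi_f=\int_{\{u\,:\,D(0,u)\in U\}}F(u)\,du.
\end{equation*}
The vectors $x_i-x_1$ are linearly independent, so $u\mapsto D(0,u)$ is a submersion at $u^*$. Hence, for all small $U$, the right-hand side is at least a fixed positive multiple of the volume of $U$. The result follows from the continuity of $\varphi_f$.
\end{proof}

\subsection{Subsets of the grid}

Our next step removes the bias that a subset of the grid may have towards some residue classes.

\begin{lemma}\label{lem:uniform}
Suppose that every grid $V_L$ has an independent subset with at least $\delta L^n$ elements. Then there are independent sets $S_r\subset V_{L_r}$, for $r$ in an infinite set of integers, and a Borel function $f:[0,1]^n\to[0,1]$ with $\int f\geq\delta$, such that $r!$ divides $L_r$ and
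\begin{equation}\label{eq:uniform}
\lim_{r\to\infty}\ L_r^{-n}\sum_{z\in S_r,\ z\equiv y\bmod q}g(z/L_r)=q^{-n}\int fg
\end{equation}
for all $q\geq1$, all $y\in\Z^n$ and all continuous functions $g$ on $[0,1]^n$.
\end{lemma}

\begin{proof}
Let $L=(r!)^{r^4+2}$ and let $S\subset V_L$ be independent with density at least $\delta$. We cut $V_L$ into $r^n$ equal cubes, called cells. Let $F_j$ be the conditional expectation of $\one_S$ given the cell and the class modulo $(r!)^j$, for the uniform measure on $V_L$. The differences $F_{j+1}-F_j$ are orthogonal, so there is $j<r^4$ with
\begin{equation*}
\|F_{j+1}-F_j\|_{L^1}\leq\|F_{j+1}-F_j\|_{L^2}\leq r^{-2}.
\end{equation*}
Put $Q=(r!)^j$. The mean of $|F_{j+1}-F_j|$ exceeds $1/r$ on at most a fraction $1/r$ of the classes modulo $Q$. Among the other classes, there is one in which $S$ has density at least $\delta-1/r$. Let $y_0\in V_Q$ represent it, and set
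\begin{equation*}
L_r=L/Q,\qquad S_r=\{z\in V_{L_r}\ :\ y_0+Qz\in S\}.
\end{equation*}
This set is independent, and the cells of $V_L$ induce $r^n$ equal cells of $V_{L_r}$, whose side is divisible by $r!$. Let $f_r$ be the step function on $[0,1]^n$ given by the densities of $S_r$ in these cells. By the choice of $y_0$, the conditional expectation of $\one_{S_r}$ given the cell and the class modulo $r!$ is within $1/r$ of $f_r(z/L_r)$ in $L^1$.

For $r\geq q$, we approximate $g$ uniformly by a function that is constant on cells. We find that the normalized sum in \eqref{eq:uniform} equals $q^{-n}\int f_rg+o(1)$. It remains to take for $f$ a weak-$*$ limit of a subsequence of the $f_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:euclid}]
We claim that, for some $L$, every independent subset of $V_L$ has fewer than $\delta L^n$ elements. Suppose not, and take $S_r$, $L=L_r$ and $f$ as in Lemma \ref{lem:uniform}. Every given positive integer divides $\tau L^2$ once $r$ is large. For $\theta$ in the torus $\T^E=(\R/\Z)^E$, let
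\begin{equation*}
T_r(\theta)=L^{-kn}\sum_{x\in S_r^k}\e(\theta\cdot D(x)).
\end{equation*}
Since $S_r$ is independent,
\begin{equation}\label{eq:zero}
L^{2E}\int_{\T^E}T_r(\theta)\,\e(-\tau L^2\theta\cdot\one)\,d\theta=0.
\end{equation}

For an integer $H\geq1$, let $\MM(H)$ be the set of $\theta$ such that every coordinate of $2\theta$ is within $H/L^2$ of a fraction with denominator at most $H$. Its measure is at most $(2H^3/L^2)^E$. Let $\theta\notin\MM(H)$. By Dirichlet's approximation theorem, some coordinate of $2\theta$ can be written as in Lemma \ref{lem:grid} with $q>H$ or $|\zeta|>H/L^2$. Lemmas \ref{lem:link} and \ref{lem:grid} then give $|T_r(\theta)|\leq(C/H)^{n/2}$. Summing over the sets $\MM(2^{l+1}H)\setminus\MM(2^lH)$, $l\geq0$, we obtain for $n>6E$
\begin{equation}\label{eq:minor}
L^{2E}\int_{\T^E\setminus\MM(H)}|T_r(\theta)|\,d\theta=O\big(H^{3E-n/2}\big),
\end{equation}
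with a constant that depends only on $n$ and $k$.

For a rational point $\rho\in\T^E$, let $q(\rho)$ be the largest denominator of a coordinate of $2\rho$. Let $\Gamma(\rho)$ be the mean of $\e(\rho\cdot D(y))$ over $y\in(V_Q)^k$, where $Q$ is any common denominator of the coordinates of $\rho$. For fixed $H$ and large $r$, the set $\MM(H)$ is the disjoint union of the boxes
\begin{equation*}
\{\rho+\zeta/L^2\ :\ \|\zeta\|_\infty\leq H/2\},\qquad q(\rho)\leq H.
\end{equation*}
We split the sum $T_r$ into residue classes modulo $Q$. By \eqref{eq:uniform},
\begin{equation*}
\lim_{r\to\infty}T_r(\rho+\zeta/L^2)=\Gamma(\rho)\,T_f(\zeta).
\end{equation*}
Also $\e(-\tau L^2\rho\cdot\one)=1$ for large $r$. By dominated convergence, \eqref{eq:zero} and \eqref{eq:minor} give
\begin{equation}\label{eq:major}
\sum_{q(\rho)\leq H}\Gamma(\rho)\int_{\|\zeta\|_\infty\leq H/2}T_f(\zeta)\,\e(-\tau\zeta\cdot\one)\,d\zeta=O\big(H^{3E-n/2}\big).
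\end{equation}

Let us show that $\sum_\rho\Gamma(\rho)$ converges absolutely and is not zero. The terms with $q(\rho)=1$ are those with $\rho\in\{0,\frac12\}^E$. Their sum is $2^E$ times the probability that $D(y)\equiv0$ modulo $2$. This congruence says that the coordinate sums of $y_1,\dots,y_k$ have the same parity, so these terms contribute $2^{E-k+1}\geq1$. In general, $|\Gamma(\rho)|\leq q(\rho)^{-n/2}$ by Lemma \ref{lem:link} and Example \ref{ex:cube}. The absolute values of the other terms therefore add up to at most
\begin{equation*}
\sum_{q\geq2}(2q^2)^Eq^{-n/2},
\end{equation*}
which is less than $1$ for large $n$.

Letting $H\to\infty$ in \eqref{eq:major}, we conclude that $\varphi_f(\tau\one)=0$. This contradicts Proposition \ref{prop:positive} and proves the claim. The set $V=(\sqrt\tau L)^{-1}V_L$ has the required property.

In a coloring of $\R^n$ with at most $1.1^n$ colors, some color class contains at least $\delta|V|$ points of $V$, and hence a regular unit simplex with $k$ vertices. Finally, a measurable set $A$ without such a simplex satisfies $\sum_{v\in V}\one_A(x+v)<\delta|V|$ for all $x\in\R^n$. Integrating over $x$ in large cubes shows that its upper density is at most $\delta$.
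\end{proof}

\begin{thebibliography}{99}

\bibitem{BGP} C. Bachoc, A. Gundert and A. Passuello, \emph{The theta number of simplicial complexes}, Israel J. Math. 232 (2019), 443--481; arXiv:1704.01836.

\bibitem{Bo} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986), 307--316.

\bibitem{COSV} D. Castro-Silva, F. M. de Oliveira Filho, L. Slot and F. Vallentin, \emph{A recursive Lov\'asz theta number for simplex-avoiding sets}, Proc. Amer. Math. Soc. 150 (2022), 3307--3322.

\bibitem{EGM} P. Erd\H{o}s, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer and E. G. Straus, \emph{Euclidean Ramsey theorems I}, J. Combin. Theory Ser. A 14 (1973), 341--363.

\bibitem{Fo} H. F\"ollmer, \emph{Time reversal on Wiener space}, in: Stochastic Processes -- Mathematics and Physics, Lecture Notes in Math. 1158, Springer, 1986, 119--129.

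\bibitem{FR} P. Frankl and V. R\"odl, \emph{A partition property of simplices in Euclidean space}, J. Amer. Math. Soc. 3 (1990), 1--7.

\bibitem{FW} P. Frankl and R. M. Wilson, \emph{Intersection theorems with geometric consequences}, Combinatorica 1 (1981), 357--368.

\bibitem{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973), 375--423.

\bibitem{HS} B. Huang and M. Sellke, \emph{Tight Lipschitz hardness for optimizing mean field spin glasses}, Comm. Pure Appl. Math. 78 (2025), 60--119.

\bibitem{KSZ} A. Kupavskii, A. Sagdeev and D. Zakharov, \emph{Cutting corners}, arXiv:2211.17150.

\bibitem{LR} D. G. Larman and C. A. Rogers, \emph{The realization of distances within sets in Euclidean space}, Mathematika 19 (1972), 1--24.

\bibitem{Leh} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 885--899.

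\bibitem{Leo} C. L\'eonard, \emph{Girsanov theory under a finite entropy condition}, in: S\'eminaire de Probabilit\'es XLIV, Lecture Notes in Math. 2046, Springer, 2012, 429--465.

\bibitem{Ma} \'A. Magyar, \emph{$k$-point configurations in sets of positive density of $\Z^n$}, Duke Math. J. 146 (2009), 1--34.

\bibitem{Na} E. Naslund, \emph{Monochromatic equilateral triangles in the unit distance graph}, Bull. Lond. Math. Soc. 52 (2020), 687--692.

\bibitem{Pr} R. I. Prosanov, \emph{Upper bounds for the chromatic numbers of Euclidean spaces with forbidden Ramsey sets}, Math. Notes 103 (2018), 243--250.

\bibitem{Ra} A. M. Raigorodskii, \emph{On the chromatic number of a space}, Russian Math. Surveys 55 (2000), 351--352.

\bibitem{Sa} A. A. Sagdeev, \emph{Exponentially Ramsey sets}, Probl. Inf. Transm. 54 (2018), 372--396.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

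\bibitem{Su} E. Subag, \emph{Free energy landscapes in spherical spin glasses}, Duke Math. J. 173 (2024), 1291--1357.

\bibitem{Za} D. Zakharov, \emph{Spherical sets avoiding orthonormal bases}, arXiv:2310.06821.

\end{thebibliography}

\end{document}
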